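\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}

\begin{document}
\title[]{Non-isometric convex domains with the same length spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The length spectrum of a convex planar domain consists of the lengths of its periodic billiard orbits and the multiples of its perimeter. The dynamical version of Kac's question asks whether it determines the domain up to isometry. We construct infinitely many pairwise non-isometric strictly convex domains with $C^\infty$ boundary and the same length spectrum, multiplicities included. The curvature of each boundary is positive except at one point. Moreover, the domains form a dense subset of a smooth one-parameter family, and no two of them have the same perimeter.
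\end{abstract}
\maketitle

Let $\Omega\subset\R^2$ be a bounded domain with $C^\infty$ boundary. Assume that it is strictly convex, that is, convex with no segment in its boundary. A periodic billiard orbit is a closed inscribed polygon which obeys the law of reflection at each vertex. It is \emph{primitive} if it is not a shorter orbit traversed several times. The \emph{length spectrum} of $\Omega$ is
\[
\mathcal L(\Omega)=\N\,\{\text{lengths of primitive periodic orbits}\}\ \cup\ \N\,|\partial\Omega| .
\]
It is the classical counterpart of the spectrum $\{\lambda_j\}$ of the Dirichlet Laplacian. When the curvature of $\partial\Omega$ is positive, the distribution $\sum_j\cos(t\sqrt{\lambda_j})$ is smooth outside $\pm\mathcal L(\Omega)\cup\{0\}$, and for a generic domain it is singular at every point of this set \cite{AM,PS}.

Kac \cite{Kac} asked whether the Dirichlet spectrum determines a domain. Gordon, Webb and Wolpert \cite{GWW} answered with a pair of non-convex polygons. The question remains open for smooth and for convex planar domains (see \cite{Z,CK}). Its dynamical version reads as follows.\medskip

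{\it Does the length spectrum determine a smooth convex planar domain up to isometry?}\medskip

Without convexity it does not, as the Penrose--Lifshits mushrooms show (see \cite{FK,Z}). These domains have two boundary parts which no orbit can both visit. Nothing can be hidden in this way in a strictly convex domain. There any two boundary points see each other, and the vertices of periodic orbits are dense in the boundary.

The main results for convex domains point towards rigidity. De Simoi, Kaloshin and Wei \cite{DKW} proved that axially symmetric domains near a circle have no nontrivial symmetric deformations preserving $\mathcal L$. Fierobe, Kaloshin and Sorrentino \cite{FKS} obtained the analogous result for dihedrally symmetric domains near an ellipse. Counterexamples are known in neighbouring problems: for the length spectrum of spheres of revolution and of Liouville tori \cite{AbM,HKLV}, and for the Steklov spectrum of convex domains \cite{HST}. The result closest to ours concerns the invariants of Marvizi and Melrose \cite{MM}, which describe how the lengths of simple orbits approach $|\partial\Omega|$. It is due to Buhovsky and Kaloshin \cite{BK}.

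\begin{theorem*}
Two non-isometric $C^\infty$ strictly convex domains can share all their Marvizi--Melrose invariants, as well as the periods and lengths of an infinite sequence of periodic orbits.
\end{theorem*}

This theorem matches one sequence of orbits and says nothing about the others. As far as we know, no smooth convex example with the whole length spectrum in common has appeared. We give such an example.

\begin{theorem}\label{thm:main}
There is a $C^\infty$ family $\Omega_t$, $t\in[0,1]$, of strictly convex planar domains with $C^\infty$ boundary such that $|\partial\Omega_t|$ is strictly increasing in $t$ and
\[
\mathcal L(\Omega_t)=\mathcal L(\Omega_0)\qquad\text{for all rational }t\in[0,1].
\]
The curvature of $\partial\Omega_t$ vanishes at exactly one point. Moreover, for rational $t$ all periodic orbits of $\Omega_t$ are non-degenerate, and there is a length-preserving bijection between the primitive periodic orbits of $\Omega_t$ and those of $\Omega_0$.
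\end{theorem}

Thus the length spectrum does not determine a smooth strictly convex domain even locally in the $C^\infty$ topology. It does not determine the perimeter either. Since the perimeter is a heat invariant, our domains have pairwise different Dirichlet spectra.

The point of zero curvature is essential to the proof. It allows the length spectrum to be dense in a half-line, and the lengths which we force to coincide have infinite multiplicity. If the curvature is positive everywhere, as it is in \cite{BK,DKW,FKS}, then $\mathcal L(\Omega)$ is a closed set of measure zero. We do not settle the question in that smaller class.

We follow the strategy of \cite{BK}. The domains share a building block, and infinitely many exact coincidences are produced by ever smaller perturbations, each of which spares the orbits obtained earlier. The new ingredient is a block in which an arbitrarily small perturbation creates an orbit of \emph{any} prescribed large length. Its construction draws on several older ideas. Unusual behaviour of glancing orbits, in the absence of positive curvature or of enough smoothness, was found by Taylor \cite{T}, Halpern \cite{H} and Mather \cite{M}. We obtain orbits by maximizing length near the vertices of a polygon, in the spirit of the anti-integrable limit \cite{AA}. Their lengths are dense by a version of Kakeya's argument on subsums of a series \cite{Kak}.

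\section{Construction of non-isometric domains with the same length spectrum}

Identify $\R^2$ with $\C$, and put $\T=\R/2\pi\mathbb Z$ and $o=-\pi/2\in\T$. A positive function $u\in C^\infty(\T)$ defines the closed curve
\[
\gamma_u(\varphi)=i+\frac{e^{i\varphi}}{u(\varphi)},
\]
whose curvature has the sign of $u''+u$. We label the points of the curve by $\varphi$. When the curve is strictly convex, we call the domain it bounds \emph{the table $u$}.

An \emph{$n$-periodic orbit} of this table, not necessarily primitive, is a critical point of
\[
L_u(\varphi_1,\dots,\varphi_n)=\sum_{j\in\mathbb Z/n}|\gamma_u(\varphi_{j+1})-\gamma_u(\varphi_j)|
\]
on the set where consecutive entries are distinct. It is \emph{non-degenerate} if the Hessian of $L_u$ there is invertible. Whether a configuration is an orbit, and what its length is, depend only on the values of $u$ and $u'$ at its vertices.

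If a polygon enters a vertex with unit velocity $e_-$ and leaves it with unit velocity $e_+$, then the gradient of its length with respect to that vertex is $e_--e_+$. At a vertex $\varphi$ of an orbit this is a positive multiple of the outer normal, so that
\begin{equation}\label{eq:impulse}
\langle e_--e_+,\,e^{i\varphi}\rangle>0 .
\end{equation}

A \emph{weight} is a continuous function $w:\T\setminus\{o\}\to(0,\infty)$ which tends to $0$ at $o$. We write
\[
\|h\|_w=\sup_{\T\setminus\{o\}}\frac{|h|+|h'|+|h''|}{w}.
\]

Our tables will differ only over an arc $I\subset\T$, and the rest of the boundary is their common block. An orbit with no vertex in $I$ belongs to all of them. The plan is to arrange that the length of every other orbit is also the length of an orbit in the common block. The next lemma makes this possible.

\begin{lemma}\label{lm:match}
There exist $u_0\in C^\infty(\T)$, a weight $w$, an open arc $I$ with $o\notin\bar I$, and $R>0$, such that every $u$ in
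\[
\mathcal U=\{u\in C^\infty(\T):\ \|u-u_0\|_w<1\}
\]
has the following properties.
\begin{enumerate}
\item[(i)] The function $u$ is positive. The curvature of $\gamma_u$ is zero at $o$ and positive elsewhere.
\item[(ii)] The perimeter of the table is at least $R$, and so is the length of any periodic orbit with a vertex in $I$.
\item[(iii)] Let $\ell\geqslant R$ and let $F\subset\T$ be finite. Then there are a function $\beta\in C_c^\infty(\T\setminus(F\cup\{o\}))$ and numbers $s_n\to0$ such that each table $u+s_n\beta$ has a primitive periodic orbit of length $\ell$, with no vertex in $I$ and at least one vertex outside $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
See Section \ref{sec:match}.
\end{proof}

Fix a nonzero $\beta_0\in C_c^\infty(I)$ with $\beta_0\leqslant0$ and $\|\beta_0\|_w<1$. The convex tables $u_0+t\beta_0$ grow strictly with $t\in[0,1]$, so their perimeter $P(t)$ is strictly increasing. Let $X$ be the set of families $U=(U_t)\in C^\infty([0,1]\times\T)$ such that
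\begin{itemize}
\item $\sup_t\|U_t-u_0\|_w<1$;
\item $U_t=U_0$ outside $I$ for all $t$;
\item the table $U_t$ has perimeter $P(t)$ for all $t$.
\end{itemize}
This set contains the family $u_0+t\beta_0$. We give it the topology defined by the $C^k$ norms and $\sup_t\|\cdot\|_w$. It is a relatively closed subset of an open subset of an affine Fr\'echet space, so the topology comes from a complete metric. Fix such a metric.

For $U\in X$ and a finite set $F\subset\T$, let $X(U,F)$ consist of those $\tilde U\in X$ for which $\tilde U_t-U_t$ and its $\varphi$-derivative vanish on $F$ for all $t$. It is closed in $X$. An orbit of $U_t$ with all its vertices in $F$ is an orbit of $\tilde U_t$ of the same length.

\begin{remark}\label{rm:perimeter}
Perimeters can be restored after a small perturbation. Let $U\in X$, let $h$ range over a finite-dimensional subspace of $C_c^\infty(\T\setminus\{o\})$, and let $\chi\in C_c^\infty(I)$ be nonnegative and nonzero. The curvature is positive over $I$, so the derivative of the perimeter in the direction $\chi$ is negative. For small $h$, the implicit function theorem gives a smooth function $\tau(t,h)$ with $\tau(t,0)=0$ such that the family
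\[
U_t+h+\tau(t,h)\chi
\]
belongs to $X$. This family tends to $U$ as $h\to0$. The support of $\chi$ may be placed in any open subarc of $I$.
\end{remark}

We also have to keep track of all the orbits of the limiting tables. Generic non-degeneracy of periodic orbits is classical (see \cite{PS}). We need a version which respects our constraints.

\begin{lemma}\label{lm:generic}
Let $U\in X$, $t\in[0,1]$ and $n\geqslant2$, and let $F\subset\T$ be finite.
\begin{enumerate}
\item[(i)] For a dense set of $\tilde U\in X(U,F)$, all $n$-periodic orbits of $\tilde U_t$ are non-degenerate.
\item[(ii)] If all $n$-periodic orbits of $U_t$ are non-degenerate, then there are finitely many of them. If in addition $F$ contains their vertices, then for all $\tilde U\in X(U,F)$ near $U$ the table $\tilde U_t$ has exactly the same $n$-periodic orbits, and they are non-degenerate.
\end{enumerate}
\end{lemma}
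\begin{proof}
See Section \ref{sec:generic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Enumerate as $(t_j,n_j)$, $j\geqslant1$, all pairs of a rational number in $[0,1]$ and an integer $n\geqslant2$. We repeatedly update a family $U\in X$, a finite set $F\subset\T$, and a finite set $\mathcal T\subset[R,\infty)$ of \emph{targets}. At the start $U$ is arbitrary and the two sets are empty. The sets only grow, and each perturbation of $U$ is made inside the current $X(U,F)$. Step $j$ has two parts.

First, use Lemma \ref{lm:generic}(i) to make the $n_j$-periodic orbits of $U_{t_j}$ non-degenerate, and add their vertices to $F$. Add to $\mathcal T$ the lengths of those among them which have a vertex in $I$, and also the numbers $P(t_j),2P(t_j),\dots,n_jP(t_j)$. All these are at least $R$, by Lemma \ref{lm:match}(ii). Choose $\epsilon_j\in(0,2^{-j})$ so that the conclusion of Lemma \ref{lm:generic}(ii) holds within distance $\epsilon_j$ of the current family. We require the sizes of all later perturbations to add up to less than $\epsilon_j$. This can be done, since each perturbation may be taken as small as we wish.

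Second, go through all the targets $\ell\in\mathcal T$, old and new. For each of them apply Lemma \ref{lm:match}(iii) to $U_0$ and the current $F$. Add $s_n\beta$, with $n$ large, to every $U_t$, and restore the perimeters by Remark \ref{rm:perimeter} with $\chi$ supported in $I\setminus F$. All tables of the family now have a common primitive orbit of length $\ell$ which avoids $I$. It has a vertex outside $F$, so it differs from all orbits produced earlier. Add its vertices to $F$.

By completeness the families converge in $X$. Let $\Omega_t$ be the tables of the limit. They have perimeter $P(t)$, and their curvature vanishes only at $o$. The limit lies in each of the closed sets $X(U,F)$ used along the way. Hence, if $\mathcal T_\infty$ is the set of all targets, every $\ell\in\mathcal T_\infty$ is the length of infinitely many primitive orbits common to all $\Omega_t$.

Furthermore, the $n_j$-periodic orbits of $\Omega_{t_j}$ are exactly those found at step $j$. So for rational $t$ the periodic orbits of $\Omega_t$ are non-degenerate and countable in number, and those with a vertex in $I$ have their lengths in $\mathcal T_\infty$.

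Now let $t$ be rational and $\ell>0$. If $\ell\in\mathcal T_\infty$, then both $\Omega_t$ and $\Omega_0$ have a countable infinity of primitive orbits of length $\ell$. If $\ell\notin\mathcal T_\infty$, then all orbits of length $\ell$ in either table avoid $I$, and so they are the same in both tables. This gives the bijection. Finally, the multiples of $P(t)$ and $P(0)$ belong to $\mathcal T_\infty$. Therefore $\mathcal L(\Omega_t)=\mathcal L(\Omega_0)$.
\end{proof}

\subsection{A proof of Lemma \ref{lm:match}}\label{sec:match}

The table will be close to a very tall isosceles triangle whose base is slightly bent and consists of infinitely many blocks. The $n$-th block has width of order $n^{-2}$ and slopes of order $4^{-n}$, which is compatible with $C^\infty$ smoothness. An orbit running along the base can take shortcuts in each block, and these adjust its length finely. Excursions between the two long sides adjust it coarsely.

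\subsubsection*{Step 1. The blocks}
Put $K=200$ and $N=2K+2$. For $n\geqslant1$ let
\[
a_n=\frac1{Nn(n+1)},\qquad \sigma_n=\frac{4^{-n}}5,\qquad \psi_n=\frac{\sigma_n}{4N},\qquad d_n=4a_n\sin^2\frac{\psi_n}4 .
\]
Since $a_n\leqslant3a_{n+1}$, we have $d_n\leqslant48d_{n+1}$, and therefore
\begin{equation}\label{eq:overlap}
Kd_{n+1}/2\geqslant2d_n .
\end{equation}
Set $\delta=Kd_1/2<1$.

Define points $v_{n,j}$, for $n\geqslant1$ and $0\leqslant j\leqslant N$, by
\[
v_{n,j-1}-v_{n,j}=a_ne^{i(\sigma_n-j\psi_n)},\qquad v_{n,N}=v_{n+1,0},\qquad \lim_{n\to\infty}v_{n,0}=0 .
\]
Put $A=v_{1,0}$. A star will denote reflection in the imaginary axis. Since $\sigma_n-N\psi_n=3\sigma_n/4>\sigma_{n+1}$, the points $v^*_{n,j}$ and $v_{n,j}$ are the vertices of a convex broken line of length $2$, which runs from $A^*$ through $0$ to $A$. We call it the \emph{floor}. Its exterior angle is $\psi_n$ at $v_{n,j}$ for $0<j<N$, and exceeds $\sigma_n/2$ at $v_{n,N}$. Leaving out one vertex $v_{n,j}$ with $0<j<N$ shortens the floor by $d_n$.

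A \emph{code} is a sequence $k=(k_1,\dots,k_n)$ with entries in $\{0,\dots,K\}$. The \emph{passage} with code $k$ is the following sequence of vertices. It goes along the floor from $A^*$ to $v^*_{n,N}$ and jumps horizontally to $v_{n,N}$. It then goes along the floor to $A$, leaving out
\[
v_{l,2},\ v_{l,4},\ \dots,\ v_{l,2k_l}\qquad\text{for each }l\leqslant n .
\]

Consider a vertex of a counterclockwise convex polygon, where the edges have directions $\theta_-<\theta_+$. A path which arrives in direction $\omega_-$ and leaves in direction $\omega_+$ \emph{fits} this vertex if
\begin{equation}\label{eq:fit}
0<\omega_+-\omega_-<\pi,\qquad \theta_-<\frac{\omega_-+\omega_+}2<\theta_+ .
\end{equation}
A passage fits each vertex $v_{n,j}$ or $v^*_{n,j}$, $1\leqslant j\leqslant N$, which it visits, and all the inequalities hold with a margin of at least $\psi_n/4$. Indeed, away from the jump we have
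\[
\theta_+-\theta_-\geqslant\psi_n,\qquad \omega_-\in\{\theta_-,\ \theta_--\psi_n/2\},\qquad \omega_+\in\{\theta_+,\ \theta_++\psi_n/2\}.
\]
At the end $v_{n,N}$ of a jump we have $\omega_-=0$, $\omega_+=\theta_+=3\sigma_n/4$ and $\theta_-<\sigma_n/4$. The start of a jump is symmetric to its end.

\subsubsection*{Step 2. The walls}
Let $Z$ be the point high on the imaginary axis from which $[A^*,A]$ is seen at a small angle $\alpha$. The floor and the two \emph{walls} $[A,Z]$ and $[Z,A^*]$ bound a convex set $\Pi$ with $i$ in its interior. Put $R=|Z-A|$. Then $R\alpha\to2\operatorname{Re}A$ as $\alpha\to0$.

Let $M$ be the set of odd integers $m$ with $1/20\leqslant m\alpha/2\leqslant1/2$. For $m\in M$, unfold the triangle $AZA^*$ around $Z$ into a fan of $m$ copies, and join the two extreme base vertices by a chord. Folded back, the chord becomes a billiard path from $A$ to $A^*$ with $m-1$ reflections at interior points of the walls. We call it the \emph{link} $m$. Its length is
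\[
\mu_m=2R\sin(m\alpha/2).
\]
It leaves $A$ in direction $\pi-(m-1)\alpha/2$, and it arrives at $A^*$ symmetrically. At $A$ we have $\theta_-<1/20\leqslant m\alpha/2$ and $\theta_+=(\pi+\alpha)/2$. So a passage followed by a link fits $A$. By symmetry, a link followed by a passage fits $A^*$.

We claim that for small $\alpha$
\begin{equation}\label{eq:net}
\min_{m,m'\in M}|\mu_m+\mu_{m'}-x|\leqslant\delta/4\qquad\text{for all }x\in[R/2,R].
\end{equation}
Take the least positive odd $m$ with $2\mu_m\geqslant x$. Then $2\mu_m-x\leqslant4R\alpha=O(1)$ and $1/8\leqslant\sin(m\alpha/2)\leqslant1/4+\alpha$. For $0\leqslant j\leqslant\alpha^{-2/3}$ the indices $m\pm2j$ lie in $M$, and
\[
\mu_{m+2j}+\mu_{m-2j}=2\mu_m\cos(j\alpha).
\]
As $j$ runs over this range, these numbers decrease in steps of size $O(\alpha^{1/3})$, and the total decrease is of order $\alpha^{-1/3}$. They therefore pass within $O(\alpha^{1/3})$ of $x$, uniformly in $x$. This proves the claim.

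Put $m_0=\min M$, so that $\mu_{m_0}\leqslant R/10+O(1)$. Fix $\alpha$ so small that \eqref{eq:net} holds, $R\geqslant100$, and $\mu_{m_0}+4\leqslant R/4$.

Links persist under perturbation. For straight walls, the second variation of length with respect to the reflection points is a sum over the segments of the path. Each term is the squared relative transversal displacement of the two ends, divided by the length of the segment. The endpoints of the path are fixed and the walls are transversal to it, so this form is positive definite. By the implicit function theorem, the link $m$ continues to a billiard path from any $p$ near $A$ to any $q$ near $A^*$, for any walls which are $C^2$-close to the straight ones near the reflection points. Its length $S_m(p,q)$ is a $C^1$ function. The gradient of $S_m$ in $p$ is minus the initial unit velocity, and its gradient in $q$ is the final unit velocity. The path depends continuously on $p$, $q$ and the walls.

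\subsubsection*{Step 3. Smoothing}
Fix $g\in C^\infty(\R)$ with $g(x)=|x|$ for $|x|\geqslant1$ and $g''>0$ on $(-1,1)$. Let $\eta>0$ be small. Near a vertex $v_{n,j}$ or $v^*_{n,j}$, $1\leqslant j\leqslant N$, with abscissa $x_0$, the floor is the graph of an affine function plus $c|x-x_0|$, where $0<c=O(\sigma_n)$. Replace $|x-x_0|$ by
\[
\eta a_n\,g\Big(\frac{x-x_0}{\eta a_n}\Big).
\]
Round $A$, $A^*$ and $Z$ in the same way, in rotated coordinates, by arcs lying within distance $\eta$ of these points. The closed arc which replaces a vertex is called its \emph{corner}. The tangents at its ends have the directions $\theta_\pm$ of the original edges.

Between $v_{n,N}$ and $v_{n,0}$, the derivative of order $r\geqslant1$ of the new graph is $O_r(\sigma_n(\eta a_n)^{1-r})$. This tends to $0$ as $n\to\infty$, so the graph is $C^\infty$ and flat at $0$. We have obtained a smooth convex curve $\gamma_{u_1}$ with $\gamma_{u_1}(o)=0$.

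Each corner lies over a closed interval of $\T$. For any other $u$, the corners of $\gamma_u$ are by definition its arcs over the same intervals. Let $I$ be the interior of the interval belonging to $Z$. We claim that for small $\eta$ the function $u=u_1$ has the following properties.

\begin{enumerate}
\item[(a)] For $m\in M$, the link $m$ is defined between any points $p,q$ of the corners of $A,A^*$. It has no reflection over $\bar I$, and $|S_m(p,q)-\mu_m|<\delta/8$.

\item[(b)] Consider three consecutive vertices in an alternating sequence of passages and links, where a link counts as a single step from $A$ to $A^*$. Place the first and the third anywhere in their corners, and move the second counterclockwise along its corner. Then the total length of the two steps has positive derivative at the start of this corner and negative derivative at its end.

\item[(c)] If $p,q,r$ lie in the corners of $v_{n,2l+1},v_{n,2l},v_{n,2l-1}$, where $1\leqslant l\leqslant K$, then
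\[
d_n/2<|p-q|+|q-r|-|p-r|<2d_n .
\]

\item[(d)] For $n\geqslant2$, consider a broken line with successive vertices in the corners of $v^*_{n,0},\dots,v^*_{n,N},v_{n,N},\dots,v_{n,0}$. Its length exceeds the distance between its ends by less than $4^{-n}$.

\item[(e)] The corners of $A^*$ and $A$ are more than $1$ apart. The lower arc which joins them, the two corners included, has length less than $3$.

\item[(f)] Over $\bar I$ the height $\operatorname{Im}\gamma_u$ exceeds $3R/4$. At points of height at least $2$, the outer normal has positive vertical component.
\end{enumerate}

Properties (a), (e) and (f) follow from Step 2 and the shape of $\Pi$ when $\eta$ is small. In (d), the broken line has length less than $3$ and its directions lie in $[-\sigma_{n-1},\sigma_{n-1}]$. The excess is thus at most $3(1-\cos\sigma_{n-1})<4^{-n}$.

In (b), the derivative with respect to arc length, at a point with tangent direction $\theta$, is
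\[
\cos(\omega_--\theta)-\cos(\omega_+-\theta)=2\sin\frac{\omega_+-\omega_-}2\,\sin\Big(\frac{\omega_-+\omega_+}2-\theta\Big).
\]
So it suffices to show that \eqref{eq:fit} survives when the vertices move inside their corners. At $A$ and $A^*$ there are finitely many cases, and continuity is enough.

Suppose that the middle vertex is $v_{n,j}$ or $v^*_{n,j}$ with $1\leqslant j\leqslant N$. The three vertices move by $O(\eta a_n)$ horizontally and by $O(\eta a_n\sigma_n)$ vertically. Here the constants do not depend on $n$ or $\eta$. The two chords have length at least $a_n/3$ and slope $O(\sigma_n)$. Hence their lengths change by a factor $1+O(\eta)$, and their directions change by $O(\eta\sigma_n)=O(\eta\psi_n)$. In view of the margin $\psi_n/4$ found in Step 1, one small $\eta$ gives (b) for all $n$.

The same estimates give (c). If $\psi$ is the exterior angle of $pqr$ at $q$, then $\psi=\psi_n(1+O(\eta))$ and
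\[
|p-q|+|q-r|-|p-r|=\frac{2|p-q|\,|q-r|\,(1-\cos\psi)}{|p-q|+|q-r|+|p-r|}=d_n(1+O(\eta)).
\]
This proves the claim. Fix $\eta$.

Properties (a), (e), (f), and (b) at $A$ and $A^*$, hold in a $C^2$-neighbourhood of $u_1$. Each remaining instance of (b), (c), (d) is a $C^1$-open condition on the restriction of $u$ to finitely many corner intervals. Every compact subset of $\T\setminus\{o\}$ is involved in only finitely many of these instances. Consequently there is a weight $w_1$ such that (a)--(f) hold whenever $\|u-u_1\|_{w_1}<1$.

It remains to bend the straight pieces. For each of them choose a smooth function $\beta_e$ equal to $1$ near the corresponding closed interval of $\T$. Take its support inside the union of that interval and the interiors of the two adjacent corner intervals, and make these supports pairwise disjoint. Put
\[
u_0=u_1+\sum_e\epsilon_e\beta_e ,\qquad \epsilon_e>0 .
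\]
Recall that $u_1''+u_1\geqslant0$, with strict inequality inside the corner intervals. If the $\epsilon_e$ are small enough, then $u_0$ is smooth and positive, it has the same Taylor series at $o$ as $u_1$, it satisfies $u_0''+u_0>0$ off $o$, and $\|u_0-u_1\|_{w_1}<1/2$. Set
\[
w=\tfrac12\min\{w_1,\ u_0,\ u_0''+u_0\}.
\]
Then every $u\in\mathcal U$ satisfies (a)--(f) and assertion (i).

Assertion (ii) follows from (f). At a lowest vertex of a periodic orbit, the inner normal bisects two chords neither of which points downwards. So that vertex has height less than $2$. An orbit with a vertex in $I$ therefore has length at least $2(3R/4-2)\geqslant R$. The same bound holds for the boundary, which passes through $0$.

\subsubsection*{Step 4. The lengths are dense in $[R,\infty)$}
Fix $u\in\mathcal U$. Given $m,m'\in M$, an integer $J\geqslant1$ and a code $k$, form the closed itinerary which consists, in this order, of
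\begin{itemize}
\item the passage with code $k$;
\item the link $m$;
\item $J$ passages with the one-term code $(0)$, joined by $J-1$ links $m_0$;
\item the link $m'$.
\end{itemize}
For each occurrence of a vertex choose a point in its corner. Let $\Phi$ be the total length of the resulting closed path, the links being measured by the functions from Step 2. Let $V(k)$ be the maximum of $\Phi$ over this product of closed arcs. By (b), the maximum is attained at an interior point. So $V(k)$ is the length of a periodic orbit, and by (a) this orbit avoids $I$.

Keep $m,m',J$ fixed for the moment. If $k'$ is obtained from $k$ by raising the $l$-th entry by one, then its itinerary has one vertex fewer. Deleting this vertex maps the configurations for $k$ onto those for $k'$, and (c) bounds the loss of length. Hence
\begin{equation}\label{eq:raise}
d_l/2\leqslant V(k)-V(k')\leqslant2d_l .
\end{equation}
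In the same way (d) gives
\[
0\leqslant V(k_1,\dots,k_{n-1},0)-V(k_1,\dots,k_{n-1})\leqslant4^{-n}.
\]
Appending an arbitrary $n$-th entry thus changes $V$ by at most $4^{-n}+2Kd_n$. It follows that
\[
W(k)=\lim_{n\to\infty}V(k_1,\dots,k_n)
\]
exists uniformly on the space $\{0,\dots,K\}^{\N}$ of infinite codes. The function $W$ is continuous in the product topology and satisfies \eqref{eq:raise}.

For a finite code $k$, possibly empty, consider the interval
\[
\Delta(k)=[\,W(k,K,K,\dots),\ W(k,0,0,\dots)\,].
\]
By \eqref{eq:raise} and continuity, its length is at least $Kd_{n+1}/2$ when $k$ has $n$ entries. In particular, $\Delta(\emptyset)$ has length at least $\delta$.

Let $k$ have $n-1$ entries. The right ends of $\Delta(k,0),\dots,\Delta(k,K)$ start at the right end of $\Delta(k)$ and decrease in steps of at most $2d_n$. By \eqref{eq:overlap}, each of these intervals has length at least $2d_n$. The last one has the same left end as $\Delta(k)$. So they cover $\Delta(k)$. By induction, for each $x\in\Delta(\emptyset)$ there is an infinite code $k$ with $x\in\Delta(k_1,\dots,k_n)$ for all $n$, and then $x=W(k)$ by continuity. We have shown that
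\begin{equation}\label{eq:interval}
W\text{ takes every value in }[\,W(0,0,\dots)-\delta,\ W(0,0,\dots)\,].
\end{equation}

Now we vary $m,m',J$. Remove from $\Phi$ the two terms which belong to the links $m$ and $m'$, and maximize what is left for the code consisting of $n$ zeros. Let $B_J$ be the limit of these maxima as $n\to\infty$. It exists by (d) and does not depend on $m,m'$. By (a),
\begin{equation}\label{eq:top}
|W(0,0,\dots)-B_J-\mu_m-\mu_{m'}|\leqslant\delta/4 .
\end{equation}
By (e), every passage has length between $1$ and $3$. Going from $J$ to $J+1$ appends one link $m_0$ and one passage to an open chain. Therefore
\[
B_1\leqslant6,\qquad 1\leqslant B_{J+1}-B_J\leqslant\mu_{m_0}+4\leqslant R/4 .
\]

Let $\ell\geqslant R$. Take the largest $J$ with $\ell-B_J\geqslant R/2$. Then $\ell-B_J<3R/4$. Choose $m,m'$ by \eqref{eq:net} for $x=\ell-B_J+\delta/2$. By \eqref{eq:top} we have $\ell\leqslant W(0,0,\dots)\leqslant\ell+\delta$. So \eqref{eq:interval} provides an infinite code $k$ with
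\begin{equation}\label{eq:limit}
\lim_{n\to\infty}V(k_1,\dots,k_n)=\ell .
\end{equation}

\subsubsection*{Step 5. Matching the length exactly}
Let $F$ be finite. Let $C$ be the corner of $v_{n_0,N}$, where $n_0\geqslant2$ is so large that the interval of $C$ misses $F$. Choose a smooth $\beta$ equal to $-1$ on this interval, whose support misses $F$, $o$, the walls and all other corner intervals. Fix $\bar s>0$ such that $u+s\beta\in\mathcal U$ for $|s|\leqslant\bar s$.

Keep the data $m,m',J,k$ of \eqref{eq:limit}. For $n>n_0$, let $V_n(s)$ be the value of $V(k_1,\dots,k_n)$ for the table $u+s\beta$. It is continuous in $s$. The itinerary visits $C$ exactly once, between the corners of $v_{n_0+1,1}$ and $v_{n_0,N-1}$. Only the two adjacent chords depend on $s$, and
\[
\frac{\partial\Phi}{\partial s}=\frac{\langle e_--e_+,\,e^{i\varphi}\rangle}{(u(\varphi)-s)^2},
\]
where $\varphi$ is the vertex in $C$. The path turns strictly to the left there. If $n_0$ is large and $\bar s$ is small, the two chords are nearly horizontal, and both $e_--e_+$ and $e^{i\varphi}$ point nearly straight down. By compactness, $\partial\Phi/\partial s\geqslant c>0$ for all configurations and all $|s|\leqslant\bar s$. The constant $c$ does not depend on $n$, because only three fixed corners are involved. Thus
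\[
V_n(s)-V_n(s')\geqslant c\,(s-s')\qquad\text{for }-\bar s\leqslant s'\leqslant s\leqslant\bar s .
\]
Since $V_n(0)\to\ell$, for large $n$ the intermediate value theorem gives $s_n$ with $V_n(s_n)=\ell$, and $s_n\to0$. The maximizing orbit has length $\ell$ and avoids $I$. It has exactly one vertex in $C$, so it is primitive and has a vertex outside $F$. This proves (iii). \qed

\subsection{A proof of Lemma \ref{lm:generic}}\label{sec:generic}

We begin with (ii). Let $u^{(j)}\to u$ in $C^2$, all these functions being in $\mathcal U$, and take an $n$-periodic orbit of each $u^{(j)}$. We claim that the lengths of their chords stay away from $0$.

Suppose that along a subsequence one chord shrinks to a point. Then its angle with the tangent line at its end tends to $0$. By the law of reflection, the same is true of the next chord at its start. That chord must shrink too, since a chord of the strictly convex curve $\gamma_u$ cannot be tangent to it. Continuing, we find that the directions of all $n$ chords become arbitrarily close to each other. This is impossible for a closed polygon, and the claim follows.

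Hence a subsequence of the orbits converges to an $n$-periodic orbit of $u$. In particular, the $n$-periodic orbits of $U_t$ form a compact set, and those of a nearby table lie close to this set. A non-degenerate critical point has a neighbourhood in which every $C^2$-close function has just one critical point, again non-degenerate. Since orbits with all vertices in $F$ persist in $X(U,F)$, assertion (ii) follows.

We turn to (i). All members of $\mathcal U$ have the same $2$-jet at $o$, so we may assume that $o\in F$. Given a configuration $(\varphi_1,\dots,\varphi_n)$ with distinct consecutive entries, list its distinct entries outside $F$ as $z=(z_1,\dots,z_r)$, where $r\geqslant0$. Its \emph{pattern} records which $z_l$, or which point of $F$, stands in each position. There are finitely many patterns.

The configurations with a given pattern are parametrized by $z$. They are covered by countably many boxes $Q=T_1\times\dots\times T_r$, where the $T_l$ are disjoint closed arcs which miss $F$ and do not cover $I$. Let $G_Q$ be the set of $\tilde U\in X(U,F)$ for which all orbits of $\tilde U_t$ in $Q$ are non-degenerate. It is open, because $Q$ is compact. By Baire's theorem it suffices to prove that $G_Q$ is dense.

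Take $\tilde U\in X(U,F)$ and write $u=\tilde U_t$. We make two arbitrarily small perturbations. Each is added to the whole family and is followed by the correction of Remark \ref{rm:perimeter}, with $\chi$ supported in $I\setminus(F\cup T_1\cup\dots\cup T_r)$. The correction has no effect on configurations in or near $Q$, so we omit it from the notation.

The first perturbation makes the number of orbits in $Q$ finite. It is not needed if $r=0$. For each $l$ choose two smooth functions which are equal near $T_l$ to $1$ and to $\varphi$ respectively, and which vanish near $F$ and near the other arcs. Let $E$ be the span of these $2r$ functions. For small $h\in E$, let $\Lambda_h(z)$ be the restriction of $L_{u+h}$ to the configurations with our pattern. Every orbit with this pattern is a critical point of $\Lambda_h$.

Let $z\in Q$ be an orbit of $u$. Consider the element of $E$ which equals $\varphi-z_l$ near $T_l$ and vanishes near the other arcs. Varying $h$ in this direction moves no vertex, and it changes $\gamma'(z_l)$ at the rate $-e^{iz_l}/u(z_l)^2$. Hence it changes only the $l$-th component of $\nabla\Lambda_h(z)$, at the rate
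\[
-\frac1{u(z_l)^2}\sum\langle e_--e_+,\,e^{iz_l}\rangle ,
\]
the sum being over all visits to $z_l$. By \eqref{eq:impulse} this is not zero. So the map $(z,h)\mapsto\nabla\Lambda_h(z)$ is a submersion on an open set $\mathcal O$ which contains $(z,0)$ for every orbit $z\in Q$ of $u$.

By Sard's theorem, for almost every $h$ all critical points $z$ of $\Lambda_h$ with $(z,h)\in\mathcal O$ are non-degenerate. For small $h$, compactness shows that these include all orbits of $u+h$ in $Q$. Fix such an $h$ and rename $u+h$ as $u$. The orbits in $Q$ are now non-degenerate critical points of the restricted length. They form a compact discrete set, so there are finitely many.

The second perturbation makes these orbits non-degenerate for the full length function. Let $Y$ be the set of their vertices other than $o$. Choose $h\in C_c^\infty(\T\setminus\{o\})$ with
\[
h=h'=0\ \text{ on }F\cup Y,\qquad h''=1\ \text{ on }Y .
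\]
Our orbits are also orbits of $u+sh$. For small $s$ there are no others in $Q$, by compactness and the non-degeneracy just obtained.

At one of these orbits, the Hessian of $L_{u+sh}$ has the form $H+sD$. The matrix $D$ is diagonal, with $D_{jj}=0$ if $\varphi_j=o$, and
\[
D_{jj}=-\frac{\langle e_--e_+,\,e^{i\varphi_j}\rangle}{u(\varphi_j)^2}\neq0
\]
otherwise. Let $H_o$ be the principal submatrix of $H$ formed by the indices with $\varphi_j=o$. No two of these indices are consecutive, so $H_o$ is diagonal. Since the curvature vanishes at $o$, its diagonal entries are
\[
|\gamma_u'(o)|^2\,\sin^2\vartheta\,\Big(\frac1{b_-}+\frac1{b_+}\Big)>0 ,
\]
where $b_\pm$ are the lengths of the two adjacent chords and $\vartheta$ is their angle with the tangent. The leading coefficient of the polynomial $\det(H+sD)$ is therefore
\[
\det H_o\prod_{\varphi_j\neq o}D_{jj}\neq0 ,
\]
an empty determinant being $1$. So for all small $s\neq0$ every orbit of $u+sh$ in $Q$ is non-degenerate. Thus $G_Q$ is dense, and (i) follows. \qed

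\begin{thebibliography}{HKLV}

\bibitem[AbM]{AbM} A. Abbondandolo, M. Mazzucchelli, \emph{Length spectrum rigidity and flexibility of spheres of revolution with one equator}, arXiv:2601.16804.

\bibitem[AM]{AM} K. G. Andersson, R. B. Melrose, \emph{The propagation of singularities along gliding rays}, Invent. Math. 41 (1977), 197--232.

\bibitem[AA]{AA} S. Aubry, G. Abramovici, \emph{Chaotic trajectories in the standard map. The concept of anti-integrability}, Physica D 43 (1990), 199--219.

\bibitem[BK]{BK} L. Buhovsky, V. Kaloshin, \emph{Non-isometric domains with the same Marvizi--Melrose invariants}, arXiv:1801.00952.

\bibitem[CK]{CK} A. Connes, M. Khalkhali, \emph{Spectral frontiers}, arXiv:2612.00194.

\bibitem[DKW]{DKW} J. De Simoi, V. Kaloshin, Q. Wei, \emph{Dynamical spectral rigidity among $\mathbb Z_2$-symmetric strictly convex domains close to a circle} (Appendix B with H. Hezari), Ann. of Math. 186 (2017), 277--314.

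\bibitem[FKS]{FKS} C. Fierobe, V. Kaloshin, A. Sorrentino, \emph{A billiard table close to an ellipse is deformationally spectrally rigid among dihedrally symmetric domains}, arXiv:2511.20062.

\bibitem[FK]{FK} S. A. Fulling, P. Kuchment, \emph{Coincidence of length spectra does not imply isospectrality}, Inverse Problems 21 (2005), 1391--1395.

\bibitem[GWW]{GWW} C. Gordon, D. L. Webb, S. Wolpert, \emph{One cannot hear the shape of a drum}, Bull. Amer. Math. Soc. 27 (1992), 134--138.

\bibitem[H]{H} B. Halpern, \emph{Strange billiard tables}, Trans. Amer. Math. Soc. 232 (1977), 297--305.

\bibitem[HKLV]{HKLV} J. Henheik, V. Kaloshin, Y. Li, A. Vig, \emph{Spectral rigidity of two-dimensional Liouville tori}, arXiv:2511.10398.

\bibitem[HST]{HST} T. Hu, J. Shi, Q. Tang, \emph{Strictly convex Steklov-isospectral plane domains}, arXiv:2608.10557.

\bibitem[Kac]{Kac} M. Kac, \emph{Can one hear the shape of a drum?}, Amer. Math. Monthly 73 (1966), 1--23.

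\bibitem[Kak]{Kak} S. Kakeya, \emph{On the partial sums of an infinite series}, Sci. Rep. T\^ohoku Imp. Univ. 3 (1914), 159--164.

\bibitem[MM]{MM} S. Marvizi, R. Melrose, \emph{Spectral invariants of convex planar regions}, J. Differential Geom. 17 (1982), 475--502.

\bibitem[M]{M} J. N. Mather, \emph{Glancing billiards}, Ergodic Theory Dynam. Systems 2 (1982), 397--403.

\bibitem[PS]{PS} V. Petkov, L. Stoyanov, \emph{Geometry of the generalized geodesic flow and inverse spectral problems}, 2nd ed., Wiley, 2017.

\bibitem[T]{T} M. E. Taylor, \emph{Grazing rays and reflection of singularities of solutions to wave equations}, Comm. Pure Appl. Math. 29 (1976), 1--38.

\bibitem[Z]{Z} S. Zelditch, \emph{Survey of the inverse spectral problem}, arXiv:math/0402356.

\end{thebibliography}

\end{document}
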